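\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Poisson}{\mathcal{P}}
\newcommand{\Energy}{\mathcal{E}}
\newcommand{\Lop}{\mathcal{L}}
\newcommand{\Per}{\operatorname{Per}}
\numberwithin{equation}{section}

\begin{document}

\title[Pointwise lower bounds for Lebesgue functions]{A weak-type Bernstein inequality, and sharp pointwise lower bounds for Lebesgue functions}
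\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bernstein's inequality turns an upper bound for a polynomial on an interval into an upper bound for its derivative. For polynomials with real zeroes we prove a sharp averaged substitute, in which the upper bound is needed only on a measurable set.

With it we settle the two questions of Erd\H{o}s (1968) on the growth, at a fixed point, of the Lebesgue functions $\lambda_n$ of an arbitrary array of interpolation nodes. First, $\limsup_n \lambda_n(x)/\log n \geq 2/\pi$ almost everywhere. More precisely, for non-decreasing $\psi$, every array has $\lambda_n(x) > \frac{2}{\pi}\log n - \psi(n)$ infinitely often at almost every $x$ if and only if $\sum_n \psi(n)/(n\log^2 n) = \infty$. Second, the points at which $\lambda_n(x) > \frac{2}{\pi}\log n - O_x(1)$ infinitely often have Hausdorff dimension one in every interval. We find the critical gauge for this set, and show that the $O_x(1)$ cannot be replaced by an absolute constant. We also obtain the sharp constant in the Erd\H{o}s--V\'ertesi bound for the measure of the set where $\lambda_n$ is small.
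\end{abstract}

\maketitle

\section{Introduction}

\subsection{A weak-type Bernstein inequality}

Let $P$ be a real polynomial of degree $n \geq 2$ with distinct zeroes $x_1 < \dots < x_n$ in $[-1,1]$. Lower bounds in interpolation theory often come down to showing that the weights $1/|P'(x_k)|$ are large in regions where $P$ is small. To measure these weights at a scale $h>0$, put
\begin{equation}\label{u-def}
 u_h(x) \coloneqq \pi \sum_{k=1}^n \frac{\Poisson_h(x-x_k)}{|P'(x_k)|}, \qquad \Poisson_h(x) \coloneqq \frac{h}{\pi(x^2+h^2)}.
\end{equation}
For a sinusoid $A\cos(\omega x)$ the corresponding sum tends to $1/A$ as $\omega h \to \infty$. Bernstein's inequality suggests that this is the extreme case, so that a bound $|P| \leq A$ should force $u_h$ to be at least about $1/A$. The local Bernstein theory of Tao \cite{tao} justifies this when $|P| \leq A$ on a whole interval and $P$ has controlled growth in a rectangle above that interval. For almost everywhere questions we need a statement that tolerates an exceptional set, on which nothing is known about $P$.

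Define a non-increasing function $\Phi \colon [0,\infty) \to (0,1]$ by
\[
 \Phi(r) \coloneqq 1 \quad (0 \leq r \leq 1), \qquad \Phi(r) \coloneqq 1 - \sqrt{1-r^{-2}} \quad (r>1).
\]

\begin{theorem}[Weak-type Bernstein inequality]\label{weak}
If $A>0$, $|x| \leq 2$ and $1/n \leq h \leq 1$, then
\begin{equation}\label{weak-eq}
 \int_\R \Poisson_h(x-y)\, \Phi\left(\frac{|P(y)|}{A}\right) dy \leq \left(1 + O\left(\frac{1}{nh}\right)\right) A\, u_h(x).
\end{equation}
In particular, the right-hand side bounds the harmonic measure at $x+ih$ of the set $\{y \in \R: |P(y)| \leq A\}$.
\end{theorem}

There is no hypothesis on the distribution of the zeroes, and no local frequency appears.

\begin{example}[Trigonometric toy model]\label{toy}
Let $P$ instead be a real trigonometric polynomial of degree $n$ with $2n$ distinct zeroes $x_k$ in $[0,2\pi)$. The same proof (see Remark \ref{toy-proof}) gives
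\[
 \left|\left\{ x \in [0,2\pi) : \sum_{k=1}^{2n} \frac{|P(x)|}{|P'(x_k)|} \leq 2s \right\}\right| \leq 2\pi s \qquad (s>0).
\]
Bernstein's inequality shows only that the supremum of the sum is at least $2$; see \cite[Theorem 1.13]{tao}.
\end{example}

\subsection{A problem of Erd\H{o}s on Lagrange interpolation}

The \emph{Lebesgue function} of the nodes $x_1,\dots,x_n$ is
\begin{equation}\label{lambda-def}
 \lambda(x) \coloneqq \sum_{k=1}^n |\ell_k(x)|, \qquad \ell_k(x) \coloneqq \frac{P(x)}{P'(x_k)(x-x_k)}.
\end{equation}
It is the norm of the functional on $C([-1,1])$ that evaluates the Lagrange interpolant at $x$. An \emph{array} is a choice of $n$ distinct nodes in $[-1,1]$ for every $n$, with no relation assumed between different $n$. We write $\lambda_n$ for its Lebesgue functions.

Following work of Faber \cite{faber} and Bernstein \cite{bernstein}, Erd\H{o}s \cite{erdos61} proved that $\sup_{[-1,1]} \lambda_n \geq \frac{2}{\pi}\log n - O(1)$ for every array. The Chebyshev nodes show that this is best possible. However, the point where $\lambda_n$ is large moves with $n$, and it is the values at a fixed point that govern pointwise convergence of interpolation. Erd\H{o}s \cite[p.~68]{erdos68}, \cite[Problem 1132]{bloom} asked whether the following hold for every array.
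\begin{itemize}
\item[(Q1)] One has $\limsup_{n \to \infty} \lambda_n(x)/\log n \geq 2/\pi$ for almost every $x \in [-1,1]$.
\item[(Q2)] There is a point $x \in (-1,1)$ with $\lambda_n(x) > \frac{2}{\pi}\log n - O(1)$ for infinitely many $n$.
\end{itemize}

In the direction of (Q1), Erd\H{o}s \cite{erdos58} showed that $\lambda_n(x)$ is unbounded almost everywhere. Erd\H{o}s and V\'ertesi \cite{ev} proved that for each $\eps>0$ and large $n$ one has $\lambda_n > \eta(\eps)\log n$ outside a set of measure $\eps$, with $\eta(\eps)>0$. V\'ertesi \cite{vertesi} obtained $\eta(\eps) = c\eps$. These results make the limit superior in (Q1) positive almost everywhere.

The closest earlier work is that of Tao \cite[Theorem 1.10]{tao}, who proved for each fixed interval $I$ that
\begin{equation}\label{tao-bounds}
 \sup_I \lambda_n \geq \frac{2}{\pi}\log n - O_I(1), \qquad \int_I \lambda_n \geq \left(\frac{4|I|}{\pi^2} - o(1)\right)\log n.
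\end{equation}
By the Baire category theorem he deduced that, for any $\omega(n) \to \infty$, one has $\lambda_n(x) \geq \frac{2}{\pi}\log n - \omega(n)$ infinitely often on a comeager set of $x$. Both (Q1) and (Q2) are left open in \cite[Remark 1.12]{tao}, as is the question of whether this comeager set has full measure. That remark also points out that (Q2) does not specify what the $O(1)$ may depend on.

\subsection{Main results}

We prove (Q1), and determine exactly which error terms it admits.

\begin{theorem}[Almost everywhere lower bound]\label{main-ae}
Let $\psi \colon \N \to [0,\infty)$ be non-decreasing, and consider the series
\begin{equation}\label{series}
 \sum_{n \geq 2} \frac{\psi(n)}{n \log^2 n}.
\end{equation}
\begin{itemize}
\item[(i)] (Divergence case) If \eqref{series} diverges, then for every array and almost every $x \in [-1,1]$ one has
\[ \lambda_n(x) > \frac{2}{\pi}\log n - \psi(n) \quad \text{for infinitely many } n. \]
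In particular, \textup{(Q1)} holds.
\item[(ii)] (Convergence case) If \eqref{series} converges, then there is an array such that for almost every $x \in [-1,1]$ one has
\[ \lambda_n(x) \leq \frac{2}{\pi}\log n - \psi(n) \quad \text{for all sufficiently large } n. \]
\end{itemize}
\end{theorem}

For instance, a loss of $\log n/\log\log n$ is admissible, and a loss of $\log n/(\log\log n)^{1+\eps}$ is not. So the comeager set above can be null, and (Q2) cannot be reached by an almost everywhere statement. It is nevertheless true. Given an array, define
\[
 S \coloneqq \left\{ x \in [-1,1] : \limsup_{n \to \infty} \left(\lambda_n(x) - \frac{2}{\pi}\log n\right) > -\infty \right\}.
\]

\begin{theorem}[Lower bound with bounded loss]\label{main-O1}\
\begin{itemize}
\item[(i)] (Existence) For every array and every interval $I \subset [-1,1]$ of positive length, $S \cap I$ has infinite Hausdorff measure for the gauge $r\log\frac1r$. In particular $S \cap I$ has Hausdorff dimension one, and \textup{(Q2)} holds with a constant depending on the array and on $x$.
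\item[(ii)] (The gauge is critical) If $\tau$ is a non-decreasing gauge with $\tau(r) = o(r\log\frac1r)$ as $r \to 0$, then there is an array for which $S$ has zero Hausdorff $\tau$-measure.
\item[(iii)] (No absolute constant) For every $M>0$ there is an array such that
\[ \limsup_{n \to \infty} \left(\lambda_n(x) - \frac{2}{\pi}\log n\right) \leq -M \quad \text{for every } x \in [-1,1]. \]
\end{itemize}
\end{theorem}

Theorem \ref{main-ae}(i) rests on an inequality for a single set of nodes, which is uniform over all measurable sets.

\begin{theorem}[Energy inequality]\label{energy}
For any $n \geq 3$ distinct nodes in $[-1,1]$ and any measurable $E \subset [-1,1]$ of positive measure,
\[
 \sup_E \lambda \geq \frac{1}{\pi |E|} \int_E \int_E \frac{dx\, dy}{|x-y| + 1/n} - O(\log\log n).
\]
The implied constant is absolute.
\end{theorem}

We do not know whether the error can be reduced to $O(1)$. The proof also gives the sharp form of the Erd\H{o}s--V\'ertesi theorem.

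\begin{corollary}[Distribution of the Lebesgue function]\label{dist}
Fix a measurable set $E \subset [-1,1]$ of positive measure.
\begin{itemize}
\item[(i)] (Sublevel sets) For every array and $0 < s < 1$,
\[ \limsup_{n \to \infty} \left|\left\{ x \in E : \lambda_n(x) \leq s \cdot \frac{2}{\pi}\log n \right\}\right| \leq s|E|. \]
For each such $s$ there is an array that attains equality.
\item[(ii)] (Moments) For every array and $p>0$,
\[ \liminf_{n \to \infty} \frac{1}{|E|} \int_E \left(\frac{\lambda_n(x)}{\frac{2}{\pi}\log n}\right)^p dx \geq \frac{1}{\pi}\int_0^\pi |\cos\theta|^p\, d\theta. \]
\end{itemize}
\end{corollary}

The Chebyshev nodes are not extremal in (i): they give $\frac{2}{\pi}\arcsin s$ in place of $s$. The case $p=1$, $E=I$ of (ii) is the second bound in \eqref{tao-bounds}, and the first bound is recovered in Remark \ref{recover}. Our proofs do not use the results of \cite{tao}.

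\subsection{Proof sketch for the lower bounds}

We prove Theorem \ref{weak} by applying the maximum principle to $\Re\sqrt{A^{-2} - P(z)^{-2}}$. Special functions of this kind are a familiar route to sharp inequalities for conjugate functions; see \cite{davis}, \cite{baernstein}, \cite{osekowski}. A related argument, which composes a Green's function with the polynomial itself, is sketched at the end of \cite[\S 3]{tao} and credited there to an anonymous commenter. Working with $1/P$ is what removes the need for an upper bound on the exceptional set.

The link with interpolation is the identity
\begin{equation}\label{scales}
 \Lambda(x) \coloneqq \frac{\pi}{2}\lambda(x) = |P(x)| \int_0^\infty u_h(x)\, \frac{dh}{h},
\end{equation}
which holds away from the nodes because $\int_0^\infty \Poisson_h(t)\frac{dh}{h} = \frac{1}{2|t|}$. If $\lambda$ is small on $E$, then \eqref{scales} bounds $|P|$ on $E$ in terms of the coarse-scale averages $u_h$. Theorem \ref{weak} then forces a fine-scale average to exceed the coarse ones on $E$. But the coarse averages are convolutions of the fine one. A symmetrization, like those in \cite{esz} and \cite[Proposition 6.1]{tao}, shows that the excess must be paid for by the boundary of $E$. This gives Theorem \ref{energy}.

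For Theorem \ref{main-ae}(i) we take $E$ to be the set where the desired bound has failed at all stages so far. These sets decrease, and each has few components. Hence any new boundary costs measure, and the total measure is finite. For Theorem \ref{main-O1}(i) we apply Theorem \ref{weak} a second time, at all scales between $1/n$ and $\log^6 n/n$, to remove the loss of $\log\log n$.

\subsection{Proof sketch for the counterexamples}

A heuristic in \cite[\S 6]{tao} predicts that if $P$ oscillates with slowly varying amplitude $1/w$, then the peaks of $\lambda$ have height about $\frac{1}{\pi w(x)}\int \frac{w(y)}{|x-y|}\,dy$, with the integral truncated at distance $1/n$. We realize this as an upper bound, with bounded error, using Bernstein--Szeg\H{o} polynomials. Lowering $w$ on a small but finely spread set then lowers $\lambda$ everywhere else. All the counterexamples come from arranging such sets.

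\subsection{Notation}

We write $X \ll Y$ or $X = O(Y)$ when $|X| \leq CY$, and $X \asymp Y$ when $X \ll Y \ll X$. The constant is absolute unless a subscript or the text says otherwise. We write $|E|$ for Lebesgue measure, $t_+$ for $\max(t,0)$, and $\langle f,g\rangle$ for $\int_\R fg$. In the phrase ``a union of $N$ intervals'', points and empty sets count as intervals. For an array, $\Lambda_n \coloneqq \frac{\pi}{2}\lambda_n$. When $n$ is large we use the parameters
\begin{equation}\label{params}
 L \coloneqq \log n, \quad \delta \coloneqq L^{-2}, \quad h_1 \coloneqq \frac{L^2}{n}, \quad h_2 \coloneqq \frac{L^6}{n}, \quad h_3 \coloneqq \frac{L^{10}}{n}.
\end{equation}

\section{Some harmonic analysis and polynomial estimates}

\subsection{Poisson averages}

The semigroup law for the Poisson kernel gives $u_{h+h'} = \Poisson_{h'} * u_h$. For $j=2,3$ put
\[ W_j(x) \coloneqq \int_{h_j}^1 u_h(x)\, \frac{dh}{h}. \]
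From \eqref{scales} and the inequality $|\Poisson_h'| \leq \Poisson_h/h$, we have on all of $\R$
\begin{equation}\label{W-props}
 |P| W_j \leq \Lambda, \qquad |(\log W_j)'| \leq 1/h_j.
\end{equation}

\begin{lemma}[Symmetrization]\label{sym}
Let $K \geq 0$ be even and integrable, and let $f>0$ and $g \geq 0$ be measurable. Then
\[ \langle g, K*g\rangle \leq \int_\R g^2\, \frac{K*f}{f}. \]
\end{lemma}

\begin{proof}
Integrate $2g(x)g(y) \leq g(x)^2 \frac{f(y)}{f(x)} + g(y)^2\frac{f(x)}{f(y)}$ against $K(x-y)\,dx\,dy$.
\end{proof}

\subsection{Logarithmic perimeter}

For a measurable set $E \subset [-1,1]$ define
\[
 D_h(E) \coloneqq |E| - \langle 1_E, \Poisson_h * 1_E\rangle = \frac12 \iint_{\R^2} |1_E(x) - 1_E(y)|\, \Poisson_h(x-y)\, dx\, dy
\]
and $\Per(E) \coloneqq \int_0^1 D_h(E)\frac{dh}{h}$. Clearly
\begin{equation}\label{D-sub}
 D_h(E) \leq |E|, \qquad D_h(E \cup E'),\ D_h(E \setminus E') \leq D_h(E) + D_h(E').
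\end{equation}
For an interval $J \subset [-1,1]$ we have $D_h(J) \ll \int_0^{|J|} \min(1,h/t)\,dt \ll \min(|J|, \sqrt{h|J|})$. Consequently
\begin{equation}\label{D-int}
 D_h(J) \ll \sqrt{h}, \qquad \Per(J) \ll \sigma(|J|), \qquad \text{where } \sigma(r) \coloneqq r\log\frac{6}{r}.
\end{equation}
On $(0,2]$ the function $\sigma$ is increasing and $\sigma(r)/r$ is decreasing.

\subsection{Level sets of the Lebesgue function}

The next lemma reflects the classical fact that $\lambda$ has a single peak between consecutive nodes \cite{lr}.

\begin{lemma}[Few components]\label{components}
For any real $t$, the set $\{x \in [-1,1] : \lambda(x) > t\}$ is a union of $n+1$ intervals.
\end{lemma}

\begin{proof}
The nodes cut $[-1,1]$ into at most $n+1$ closed intervals. On any one of them, say $J$, the function $\lambda$ agrees with a polynomial $q = \sum_k \pm\ell_k$ of degree at most $n-1$. The values $q(x_k) = \pm1$ alternate in sign, except across $J$. So $q$ has at least $n-2$ real zeroes, and therefore only real zeroes. Since $q \geq |\sum_k \ell_k| = 1$ on $J$, the function $\log q$ is concave on $J$. Its superlevel sets in $J$ are thus intervals.
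\end{proof}

\section{Proof of the weak-type Bernstein inequality}

Write $G \coloneqq 1/P$ and $u(x+ih) \coloneqq u_h(x)$. Then $u$ is positive and harmonic in the upper half-plane, and it vanishes continuously at every real point other than a node. For any polynomial $T$ of degree less than $n$ we have
\begin{equation}\label{pf}
 T(z)G(z) = \sum_{k=1}^n \frac{T(x_k)}{P'(x_k)(z-x_k)}.
\end{equation}
Taking $T=1$ gives $|\Im G| \leq u$.

Put $t \coloneqq 1/A$ and $V(\zeta) \coloneqq \Re\sqrt{t^2-\zeta^2}$, where the square root has non-negative real part. The function $V$ is continuous and non-negative on $\C$. It vanishes on the slits $\{\zeta \in \R : |\zeta| \geq t\}$ and is harmonic off them, so it is subharmonic. From
\[ 2V(\zeta)^2 = |t^2-\zeta^2| + \Re(t^2-\zeta^2), \qquad |t^2-\zeta^2| \leq t^2 + |\zeta|^2 \]
we get $t^2 - |\zeta|^2 \leq V(\zeta)^2 \leq t^2 + (\Im\zeta)^2$, and hence
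\begin{equation}\label{V-bounds}
 t - |\zeta| \leq V(\zeta) \leq t + |\Im\zeta|.
\end{equation}

It follows that $V(G) - u$ is subharmonic in the upper half-plane and bounded above by $t$. At every real point other than a node, its boundary value is given by the bounded continuous function $t - t\Phi(|P|/A)$. By the extended maximum principle \cite[Theorem 3.6.9]{ransford}, which allows finitely many exceptional boundary points for functions bounded above, $V(G)-u$ is at most the Poisson integral of this function. Using the lower bound in \eqref{V-bounds} and rearranging, we obtain
\begin{equation}\label{exact}
 \int_\R \Poisson_h(x-y)\,\Phi\left(\frac{|P(y)|}{A}\right) dy \leq A\bigl(u_h(x) + |G(x+ih)|\bigr).
\end{equation}

It remains to show that $|G(z)| \ll u_h(x)/(nh)$ for $z = x+ih$ with $|x| \leq 2$ and $1/n \leq h \leq 1$. Let $T$ be the Chebyshev polynomial of degree $m \coloneqq n-1$. Differentiating \eqref{pf} for $1$ and for $T$, we see that $|G'(z)|$ and $|(TG)'(z)|$ are both at most $u_h(x)/h$. By the product rule,
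\[ |T'(z)|\,|G(z)| \leq (1+|T(z)|)\, u_h(x)/h. \]
Write $z = \cos\vartheta$ and $v \coloneqq |\Im\vartheta|$. Then $\sinh v \geq h \geq 1/n$, so $mv \gg 1$. Moreover
\[ |T(z)| \leq \cosh(mv), \qquad |T'(z)| = \frac{m|\sin m\vartheta|}{|1-z^2|^{1/2}} \gg m\sinh(mv). \]
Thus $(1+|T(z)|)/|T'(z)| \ll 1/n$, and Theorem \ref{weak} follows. \qed

\begin{remark}\label{toy-proof}
In Example \ref{toy}, $G(z)$ differs from $\sum_k \frac{1}{2P'(x_k)}\cot\frac{z-x_k}{2}$ by a real constant. So \eqref{exact} holds with $u(z) = -\Im\sum_k \frac{1}{2|P'(x_k)|}\cot\frac{z-x_k}{2}$. As $h \to \infty$ we have $G \to 0$ and $u \to \frac12\sum_k |P'(x_k)|^{-1}$, which gives the stated bound.
\end{remark}

We will apply Theorem \ref{weak} with a slowly varying level in place of $A$.

\begin{lemma}[Slowly varying level]\label{local}
Let $n$ be large, $|x| \leq 2$, $1/n \leq h \leq 1$ and $\Lambda_0>0$. Let $W$ be a positive function on $\R$ with $|(\log W)'| \leq \delta^2/h$. Suppose that $\varphi \colon \R \to [0,1]$ is measurable and
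\[ \varphi(y) \leq \Phi\left(\frac{|P(y)|W(y)}{\Lambda_0}\right) \quad \text{whenever } |y-x| \leq h/\delta. \]
Then
\[ \bigl(\Poisson_h * \varphi(x) - \delta\bigr) W(x) \leq \left(1 + O\left(\delta + \frac{1}{nh}\right)\right)\Lambda_0\, u_h(x). \]
\end{lemma}

\begin{proof}
Apply Theorem \ref{weak} with $A \coloneqq e^\delta\Lambda_0/W(x)$. If $|y-x| \leq h/\delta$ then $W(y) \geq e^{-\delta}W(x)$, and so $\Phi(|P(y)|/A) \geq \varphi(y)$. The remaining $y$ have mass at most $\delta$ under $\Poisson_h(x-y)\,dy$.
\end{proof}

\section{The energy inequality}

Define the bilinear form
\[ \Energy_n(\varphi,\varphi') \coloneqq \int_{1/n}^1 \langle\varphi, \Poisson_h * \varphi'\rangle\, \frac{dh}{h}. \]
It is symmetric and positive semi-definite, because $\Poisson_h = \Poisson_{h/2} * \Poisson_{h/2}$.

\begin{proposition}[Energy bound]\label{en-prop}
Let $n \geq 3$ and $\Lambda_0>0$. If $\varphi$ is measurable, vanishes outside $[-1,1]$, and obeys $0 \leq \varphi \leq \Phi(\Lambda/\Lambda_0)$, then
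\[ \Energy_n(\varphi,\varphi) \leq (\Lambda_0 + O(\log L))\int_\R \varphi. \]
\end{proposition}

\begin{proof}
Since $\varphi \leq 1$, we have $\Energy_n(\varphi,\varphi) \leq L\int\varphi$. We may therefore assume that $n$ is large and $\Lambda_0 \leq L$. Put $\tilde\varphi \coloneqq \Poisson_{h_1} * \varphi$ and $g \coloneqq (\tilde\varphi - \delta)_+$. For $|x|>2$ we have $\tilde\varphi(x) \leq h_1 \leq \delta$, so $g(x)=0$. For $|x| \leq 2$, \eqref{W-props} allows us to apply Lemma \ref{local} with $h=h_1$ and $W=W_2$. Hence on all of $\R$,
\[ g\,\frac{W_2}{u_{h_1}} \leq (1+O(\delta))\Lambda_0 \leq \Lambda_0 + O(1). \]
Now $W_2 = K * u_{h_1}$, where $K \coloneqq \int_{h_2}^1 \Poisson_{h-h_1}\frac{dh}{h}$ has mass at most $L$. By Lemma \ref{sym},
\[ \langle g, K*g\rangle \leq (\Lambda_0 + O(1))\int g \leq (\Lambda_0+O(1))\int\varphi. \]
Since $0 \leq \tilde\varphi - g \leq \delta$, we have
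\[ \langle\tilde\varphi, K*\tilde\varphi\rangle - \langle g,K*g\rangle = \langle\tilde\varphi-g, K*(\tilde\varphi+g)\rangle \leq 2\delta L\int\varphi. \]
Finally,
\[ \langle\tilde\varphi,K*\tilde\varphi\rangle = \int_{h_2}^1 \langle\varphi,\Poisson_{h+h_1}*\varphi\rangle\frac{dh}{h} \geq \int_{2h_2}^1 \langle\varphi,\Poisson_h*\varphi\rangle\frac{dh}{h} \geq \Energy_n(\varphi,\varphi) - \log(2nh_2)\int\varphi. \]
As $\log(2nh_2) \ll \log L$, the last three displays give the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{energy}]
Taking $\varphi = 1_E$ and $\Lambda_0 = \sup_E\Lambda$ gives
\begin{equation}\label{en-D}
 \sup_E\Lambda \geq \frac{\Energy_n(1_E,1_E)}{|E|} - O(\log L) = L - \frac{1}{|E|}\int_{1/n}^1 D_h(E)\frac{dh}{h} - O(\log L).
\end{equation}
For $0<|t| \leq 2$, the kernel of $\Energy_n$ is
\[ \int_{1/n}^1\Poisson_h(t)\frac{dh}{h} = \frac{\arctan(n|t|) - \arctan|t|}{\pi|t|} = \frac{1}{2(|t|+1/n)} + O\left(1 + \frac{n}{(1+n|t|)^2}\right). \]
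The error term has integral $O(1)$ over $[-2,2]$, so it contributes $O(|E|)$ to $\Energy_n(1_E,1_E)$. Multiplying by $2/\pi$ finishes the proof.
\end{proof}

\begin{proof}[Proof of the inequalities in Corollary \ref{dist}]
Fix $0<s<1$, and put $X_n \coloneqq \Lambda_n/L$ and $\varphi_n \coloneqq 1_E\Phi(X_n/s)$. Since $\Poisson_h*1_E \to 1_E$ in $L^1$ as $h \to 0$, we have $\Energy_n(\varphi_n,1_E) = L(\int\varphi_n + o(1))$. Also $\Energy_n(1_E,1_E) \leq L|E|$. The Cauchy--Schwarz inequality and Proposition \ref{en-prop} now give
\[ \left(\int\varphi_n + o(1)\right)^2 \leq (s+o(1))\,|E|\int\varphi_n. \]
Therefore
\begin{equation}\label{phi-dist}
 \limsup_{n\to\infty}\int_E\Phi(X_n/s) \leq s|E|.
\end{equation}
This implies the inequality in (i). For (ii), scaling shows that for $X>0$,
\[ \int_0^\infty (1-\Phi(X/s))\,s^{p-1}\,ds = X^p\int_0^1\sqrt{1-s^2}\,s^{p-1}\,ds. \]
By \eqref{phi-dist} and Fatou's lemma,
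\[ \liminf_{n\to\infty}\frac{1}{|E|}\int_E X_n^p \geq \frac{\int_0^1(1-s)s^{p-1}\,ds}{\int_0^1\sqrt{1-s^2}\,s^{p-1}\,ds} = \frac{\Gamma(\frac{p+1}{2})}{\sqrt\pi\,\Gamma(\frac p2+1)} = \frac1\pi\int_0^\pi|\cos\theta|^p\,d\theta. \qedhere \]
\end{proof}

The equality case of (i) is treated in Section \ref{sharp-dist}.

\section{Proof of Theorem \ref{main-ae}(i)}\label{ae-sec}

Let $n_k \coloneqq 2^{2^k}$. The sum of $1/(n\log^2 n)$ over $n_k \leq n < n_{k+1}$ is comparable to $2^{-k}$. As $\psi$ is monotone, \eqref{series} converges if and only if
\begin{equation}\label{condensed}
 \sum_k 2^{-k}\psi(n_k) < \infty.
\end{equation}

Suppose that the conclusion fails on a set of positive measure. We will deduce \eqref{condensed}. There are $k_0$ and $c>0$ such that the decreasing sets
\[ F_k \coloneqq \left\{x \in [-1,1] : \Lambda_{n_j}(x) \leq \log n_j - \frac\pi2\psi(n_j) \text{ for all } k_0 \leq j \leq k\right\} \qquad (k \geq k_0) \]
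all have measure at least $c$. Let implied constants depend on $k_0$. By \eqref{en-D} with $n = n_k$ and $E = F_k$,
\begin{equation}\label{psi-bound}
 c\,\psi(n_k) \ll k + \int_{1/n_k}^1 D_h(F_k)\frac{dh}{h}.
\end{equation}

By Lemma \ref{components}, $F_j$ is a union of $O(n_j)$ intervals. Suppose that $k_0 \leq j \leq k-3$ and $1/n_{j+3} \leq h \leq 1/n_{j+2}$. Since $n_{j+2} = n_j^4$, the bounds \eqref{D-sub} and \eqref{D-int} give
\[ D_h(F_k) \leq D_h(F_j) + |F_j\setminus F_k| \ll \frac{1}{n_j} + \sum_{j \leq i<k}|F_i\setminus F_{i+1}|. \]
This range of $h$ has $dh/h$-measure $O(2^j)$. The remaining range $h \geq 1/n_{k_0+2}$ contributes $O(1)$ to \eqref{psi-bound}. Summing in $j$, we find that
\[ c\,\psi(n_k) \ll k + \sum_{k_0 \leq i<k}2^i|F_i\setminus F_{i+1}|. \]
Multiply by $2^{-k}$ and sum over $k$. The sets $F_i\setminus F_{i+1}$ are disjoint subsets of $[-1,1]$, so the right-hand side has a finite sum. This proves \eqref{condensed}, and hence the first assertion. Taking $\psi(n) = \eps\log n$ and letting $\eps \to 0$ along a sequence gives (Q1). \qed

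\section{Proof of Theorem \ref{main-O1}(i)}

\subsection{Recovering the microscopic scales}

The loss of $\log L$ in Proposition \ref{en-prop} came from discarding the scales $h<h_2$ in \eqref{scales}. We can recover them when the sets involved have few components. The two different tolerances below reflect the square root singularity of $\Phi$ at $1$.

\begin{proposition}[Two-level bound]\label{two}
There is an absolute constant $C_0$ with the following property. Fix $M \geq 0$ and let $n\to\infty$ along some sequence. For each $n$ let $F \subset E \subset [-1,1]$ be sets, each a union of at most $n/L^{12}$ intervals. Suppose that
\[ B \coloneqq \{x \in E : \Lambda_n(x)>L\}, \qquad B_F \coloneqq \{x \in F : \Lambda_n(x)>L-M\} \]
obey $|B| \leq L^{-3/2}$ and $|B_F| = o(L^{-1/2})$. Then
\[ M|F| \leq C_0|E| + 2\Per(E) + o(1). \]
\end{proposition}

\begin{proof}
Write $\Lambda = \Lambda_n$. Let $E^\circ$ be the set of $x$ with $[x-2h_3,x+2h_3]\subset E$, and define $F^\circ$ in the same way. Then $|E\setminus E^\circ|$ and $|F\setminus F^\circ|$ are $O(L^{-2})$.

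\emph{Step 1: the microscopic scales.} Suppose that $[y-h_3,y+h_3]\subset E$ and $1/n \leq h \leq h_2$. On $E\setminus B$ we have $|P|W_3 \leq L$. So Lemma \ref{local} applies at $y$ with $W=W_3$, $\Lambda_0=L$ and $\varphi = 1-1_B$, and gives
\[ u_h(y) \geq \left(1 - \Poisson_h*1_B(y) - O\left(\delta+\frac1{nh}\right)\right)\frac{W_3(y)}{L}. \]
Put $b \coloneqq \int_{1/n}^{h_2}\Poisson_h*1_B\,\frac{dh}{h}$ and $B' \coloneqq B\cup\{b>1\}$. Since $\int b = 6|B|\log L$, Markov's inequality gives $|B'| = o(1/L)$. If also $y\notin B'$, then integrating in $h$ yields
\[ \int_{1/n}^{h_2}u_h(y)\frac{dh}{h} \geq \kappa W_3(y), \qquad \kappa \coloneqq \frac{6\log L - C_0}{L}, \]
for an absolute constant $C_0 \geq 0$. For large $n$ we have $0<\kappa<1$. Set $W \coloneqq W_2+\kappa W_3$. By \eqref{scales},
\begin{equation}\label{improved}
 |P(y)|W(y) \leq \Lambda(y) \leq L \qquad \text{if } [y-h_3,y+h_3]\subset E \text{ and } y\notin B'.
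\end{equation}
By \eqref{W-props} we also have $|(\log W)'| \leq 1/h_2$.

\emph{Step 2: a second application of the weak-type inequality.} Let $x\in E^\circ$. We claim that Lemma \ref{local} applies at $x$ with this $W$ and with
\[ h = h_1, \qquad \Lambda_0 = L - M1_{F^\circ}(x), \qquad \varphi = \left(1 - 1_{B'} - \sqrt{2M/L}\,1_{B_F}\right)_+. \]
Indeed, let $|y-x| \leq h_1/\delta$. We may assume $y\notin B'$, so that \eqref{improved} holds. If $x\notin F^\circ$, then $|P(y)|W(y) \leq \Lambda_0$. If $x \in F^\circ$, then $y\in F$, and the same bound holds unless $y\in B_F$. In that last case,
\[ \Phi\left(\frac{|P(y)|W(y)}{\Lambda_0}\right) \geq \Phi\left(\frac{L}{L-M}\right) \geq 1-\sqrt{2M/L}. \]
This proves the claim.

Put $\beta \coloneqq \Poisson_{h_1}*(1_{B'}+\sqrt{2M/L}\,1_{B_F})$, so that $\int\beta = o(1/L)$. The lemma gives
\[ (1-\beta(x)-\delta)W(x) \leq (1+O(\delta))(L-M1_{F^\circ}(x))\,u_{h_1}(x). \]
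Let $E' \coloneqq \{x\in E^\circ : \beta(x) \leq 1/2\}$. Then $|E\setminus E'| = o(1/L)$, and on $E'$ we have
\[ W/u_{h_1} \leq L - M1_{F^\circ} + O(L\delta+L\beta). \]
Integrating, we obtain
\begin{equation}\label{upper}
 \int_{E'}\frac{W}{u_{h_1}} \leq L|E| - M|F| + o(1).
\end{equation}

\emph{Step 3: symmetrization.} We have $W = K*u_{h_1}$, where
\[ K \coloneqq \int\Poisson_{h-h_1}\,d\mu(h), \qquad d\mu(h) \coloneqq \left(1_{[h_2,1]}(h)+\kappa1_{[h_3,1]}(h)\right)\frac{dh}{h}. \]
The total mass of $\mu$ is
\[ (L-6\log L)+\kappa(L-10\log L) = L-C_0+o(1). \]
By Lemma \ref{sym} with $g=1_{E'}$,
\begin{align*}
 \int_{E'}\frac{W}{u_{h_1}} &\geq \langle1_{E'},K*1_{E'}\rangle \geq \langle1_E,K*1_E\rangle - O(L|E\setminus E'|) \\
 &= (L-C_0)|E| - \int D_{h-h_1}(E)\,d\mu(h) - o(1).
\end{align*}
Since $d\mu(h) \leq 2\,dh/(h-h_1)$, the last integral is at most $2\Per(E)$. Comparison with \eqref{upper} completes the proof.
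\end{proof}

\begin{remark}\label{recover}
Taking $E=F=I$ to be a fixed interval recovers the first bound in \eqref{tao-bounds}.
\end{remark}

\subsection{Beurling--Carleson sets}

The \emph{gaps} of a compact set $E\subset[-1,1]$ are the components of $[-1,1]\setminus E$. We call $E$ a \emph{Beurling--Carleson set} if $\sum_J\sigma(|J|)<\infty$, where $J$ ranges over the gaps. Since $\sigma(r)/r$ is decreasing, we have the following criterion:
\begin{itemize}
\item[($*$)] If $[-1,1]\setminus E$ is covered, up to a null set, by intervals $U_i\subset[-1,1]\setminus E$ with $\sum_i\sigma(|U_i|)<\infty$, then $E$ is a Beurling--Carleson set.
\end{itemize}

\begin{proposition}[Hitting property]\label{hit}
For every array, $S$ meets every Beurling--Carleson set of positive measure.
\end{proposition}

\begin{proof}
Suppose that $E$ is such a set and that $\Lambda_n(x)-\log n\to-\infty$ for every $x\in E$. By ($*$), we may replace $E$ by the support of the measure $1_E\,dx$. The Baire category theorem then provides a closed interval $I$, centered at a point of $E$, such that $\Lambda_n \leq \log n$ on $E\cap I$ for all large $n$. The set $E\cap I$ has positive measure, and it is a Beurling--Carleson set by ($*$). Replacing $E$ by it, we may assume that
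\begin{equation}\label{baire}
 \sup_E\Lambda_n \leq \log n \quad \text{for all large } n.
\end{equation}

We work along the sequence $N_j \coloneqq 2^{j^2}$, for which $L\asymp j^2$. Let $E_j\supset E$ be obtained from $[-1,1]$ by deleting the gaps of $E$ of length at least $1/N_{j-1}$. It is a union of $O(N_{j-1})$ intervals. By \eqref{D-sub} and \eqref{D-int},
\[ C_E \coloneqq \sup_j\Per(E_j)<\infty. \]
Let $\gamma_j$ be the total length of the gaps $J$ with $1/N_{j+1} \leq |J|<1/N_{j-1}$. Each gap is counted for at most two values of $j$, so the Beurling--Carleson condition gives $\sum_jj^2\gamma_j<\infty$.

For large $j$, Lemma \ref{components} and \eqref{baire} show that $\{x\in[-1,1]:\Lambda_{N_j}(x)>\log N_j\}$ is a union of $N_j+1$ intervals, each inside a single gap of $E$. Sorting these intervals by the length of that gap, we get
\begin{equation}\label{B-small}
 |\{x\in E_j:\Lambda_{N_j}(x)>\log N_j\}| \leq \gamma_j+\frac{N_j+1}{N_{j+1}} \leq \gamma_j+4^{-j}.
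\end{equation}

Now fix any $M>0$. Since $\Lambda_n-\log n\to-\infty$ pointwise on $E$, there is $j_0$ such that the decreasing sets
\[ F_j \coloneqq \{x\in[-1,1]:\Lambda_{N_i}(x) \leq \log N_i-M \text{ for all } j_0 \leq i \leq j\} \]
all obey $|F_j\cap E| \geq |E|/2$. Each $F_j$ is a union of $O(N_j)$ intervals. The series $\sum_j(j^2\gamma_j+|F_{j-1}\setminus F_j|)$ converges and the harmonic series does not. Hence along some sequence of $j$,
\begin{equation}\label{good-j}
 \gamma_j = o(j^{-3}), \qquad |F_{j-1}\setminus F_j| = o(1/j).
\end{equation}

Along this sequence, apply Proposition \ref{two} with $n=N_j$ to the sets $F_{j-1}\cap E_j\subset E_j$. Both are unions of $O(N_{j-1}) = O(4^{-j}n)$ intervals, and this is fewer than $n/L^{12}$ for large $j$. The hypothesis on $B$ follows from \eqref{B-small} and \eqref{good-j}. The hypothesis on $B_F$ follows from \eqref{good-j}, because $B_F\subset F_{j-1}\setminus F_j$. We conclude that
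\[ M|E|/2 \leq 2C_0+2C_E. \]
As $M$ was arbitrary, this is a contradiction.
\end{proof}

To finish the proof of Theorem \ref{main-O1}(i), we may take $I$ closed. The gauges $r\log\frac1r$ and $\sigma(r)$ define the same Hausdorff measure. Suppose that $S\cap I$ has finite measure for them. Then there is a constant $C$ such that, for every small $\eta>0$, the set $S\cap I$ is covered by open intervals $U_i$ of length at most $\eta$ with $\sum_i\sigma(|U_i|) \leq C$. For small $\eta$ this forces $\sum_i|U_i| \leq C/\log(6/\eta)<|I|$. So the compact set $I\setminus\bigcup_iU_i$ has positive measure. It is a Beurling--Carleson set by ($*$), and it misses $S$. This contradicts Proposition \ref{hit}. \qed

\section{Modulated Chebyshev nodes}

\subsection{Prescribing the amplitude}

Write $\T \coloneqq \R/2\pi\Z$, and let $\|\theta\|$ be the distance from $\theta$ to $2\pi\Z$. The nodes in the next lemma are zeroes of Bernstein--Szeg\H{o} polynomials \cite[\S 2.6]{szego}.

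\begin{lemma}[Prescribed amplitude]\label{mod}
Let $0<a \leq 1$ and let $n$ be sufficiently large depending on $a$. Let $w\colon\T\to[a,1]$ be even, with Lipschitz constant at most $n/L^2$. Then there are $n$ distinct nodes in $(-1,1)$ such that for all $\theta$,
\[ \lambda(\cos\theta) \leq \frac{1}{\pi w(\theta)}\int_{1/n \leq |t| \leq \pi}\frac{w(\theta+t)}{|t|}\,dt+O_a(1). \]
\end{lemma}

\begin{proof}
Let implied constants depend on $a$, and put $d \coloneqq \lfloor n/L\rfloor$. By Jackson's theorem, some even trigonometric polynomial of degree at most $d$ is within $O(1/L)$ of $w^{-2}$. It is positive for large $n$. By the Fej\'er--Riesz theorem \cite[\S 1.2]{szego} it equals $|Q(e^{i\theta})|^2$, where $Q$ is a real polynomial of degree at most $d$ with no zeroes in the closed unit disk and $Q(0)>0$. Write
\[ e^{in\theta}Q(e^{-i\theta}) = A(\theta)e^{i\Theta(\theta)}, \]
where $A>0$ is even and $\Theta(\theta)-n\theta$ is smooth, odd and $2\pi$-periodic. Bernstein's inequality gives $|Q'|\ll d$ on the unit circle. Hence
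\begin{equation}\label{A-Theta}
 A(\theta) = \frac{1+O(1/L)}{w(\theta)}, \qquad \Theta'(\theta) = (1+O(1/L))\,n.
\end{equation}

The real part $A(\theta)\cos\Theta(\theta)$ equals $P(\cos\theta)$ for a real polynomial $P$ of degree exactly $n$. For $k\in\Z$ define $\theta_k$ by $\Theta(\theta_k) = (k-\frac12)\pi$. Since $\Theta(0)=0$ and $\Theta(\pi)=n\pi$, the zeroes of $P$ are the distinct points $\cos\theta_1,\dots,\cos\theta_n\in(-1,1)$. We take these as the nodes. For $1 \leq k \leq n$ we have
\[ |P'(\cos\theta_k)| = \frac{A(\theta_k)\Theta'(\theta_k)}{\sin\theta_k}, \qquad \frac{\sin\theta_k}{\cos\theta-\cos\theta_k} = \frac12\cot\frac{\theta_k-\theta}{2}+\frac12\cot\frac{\theta_k+\theta}{2}. \]
The points $\pm\theta_1,\dots,\pm\theta_n$ represent all the $\theta_k$ modulo $2\pi$. Also $A$ and $\Theta'$ are even, and $\frac12|\cot\frac t2| \leq 1/|t|$ for $|t| \leq \pi$. So away from the nodes (where $\lambda=1$ and there is nothing to prove), \eqref{lambda-def} gives
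\[ \lambda(\cos\theta) \leq \sum_{k\in\Z:\ |\theta_k-\theta| \leq \pi}\frac{A(\theta)\,|\cos\Theta(\theta)|}{A(\theta_k)\,\Theta'(\theta_k)\,|\theta_k-\theta|}. \]

There are $O(1)$ terms with $|\theta_k-\theta| \leq 10/n$. Each of them is $O(1)$, because $|\cos\Theta(\theta)| \leq 2n|\theta_k-\theta|$. In the other terms we bound the cosine by $1$. By \eqref{A-Theta}, $\theta_{k+1}-\theta_k = (1+O(1/L))\pi/n$, and $w$ varies by $O(L^{-2})$ on $[\theta_k,\theta_{k+1}]$. Each such term is therefore at most
\[ \frac{1+O(1/L)}{\pi w(\theta)}\int_{\theta_k}^{\theta_{k+1}}w(t)\left(\frac{1}{|t-\theta|}+O\left(\frac{1}{n|t-\theta|^2}\right)\right)dt. \]
These intervals of integration lie in $\{1/n \leq |t-\theta| \leq \pi+4/n\}$. The main terms sum to $O(L)$, so all the errors sum to $O(1)$.
\end{proof}

For a Lipschitz function $g$ on $\T$, define
\[ \Lop g(\theta) \coloneqq \int_{|t| \leq \pi}\frac{g(\theta+t)-g(\theta)}{|t|}\,dt. \]
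Suppose that $g\colon\T\to[0,\frac12]$ is even, with Lipschitz constant at most $n/L^2$. The range $|t|<1/n$ contributes $O(1)$ to $\Lop g$. So for $n$ larger than an absolute constant, Lemma \ref{mod} with $w=1-g$ gives nodes for which
\begin{equation}\label{gain}
 \lambda(\cos\theta) \leq \frac2\pi\log n-\frac1\pi\Lop g(\theta)+O(1) \qquad \text{whenever } \Lop g(\theta) \geq 0.
\end{equation}

We also need an elementary estimate. If $\chi \geq 0$ is a function on $\T$ with mean $\bar\chi$, $m \geq 2$ is an integer, and $2\pi/m \leq r \leq \pi$, then summing over periods gives
\begin{equation}\label{periods}
 \int_{2\pi/m \leq |t| \leq r}\frac{\chi(m(\theta+t))}{|t|}\,dt = \bar\chi\,\bigl(2\log(mr)+O(1)\bigr).
\end{equation}

\subsection{Proof of Theorems \ref{main-ae}(ii) and \ref{main-O1}(ii)}

For an integer $m \geq 2$ and $0<\eps \leq 1$, let
\[ H(m,\eps) \coloneqq \{\cos\theta:\|m\theta\|<\eps\}. \]
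This is a union of $m$ intervals of length at most $2\eps/m$. Take $\chi(\theta) \coloneqq \frac12(1-\|\theta\|/\eps)_+$, which has mean $\eps/(4\pi)$, and $g(\theta) \coloneqq \chi(m\theta)$. If $\cos\theta\notin H(m,\eps)$ then $g(\theta)=0$. In that case $\Lop g(\theta)$ is non-negative and at least the left-hand side of \eqref{periods} with $r=\pi$. By \eqref{gain}, whenever $n$ is large and $m/\eps \leq n/L^2$, there are $n$ nodes with
\begin{equation}\label{holes}
 \lambda(x) \leq \frac2\pi\log n-\frac{\eps\log m}{2\pi^2}+O(1) \qquad \text{for all } x\in[-1,1]\setminus H(m,\eps).
\end{equation}

Suppose that \eqref{series} converges. With $n_k$ as in Section \ref{ae-sec}, put
\[ m_k \coloneqq n_{k-1} = \sqrt{n_k}, \qquad \eps_k \coloneqq 100\cdot2^{-k}(\psi(n_{k+1})+k). \]
Then $\sum_k\eps_k<\infty$ by \eqref{condensed}. For large $k$ and $n_k \leq n<n_{k+1}$, we have $\eps_k \leq 1$ and $m_k/\eps_k \leq n/L^2$. For these $n$ we use the nodes in \eqref{holes} with parameters $m_k,\eps_k$; the finitely many remaining rows are arbitrary. Since $\eps_k\log m_k/(2\pi^2) \geq \psi(n)+k$, we get $\lambda_n \leq \frac2\pi\log n-\psi(n)$ outside $H(m_k,\eps_k)$ once $k$ is large. By the Borel--Cantelli lemma, almost every $x$ lies in only finitely many of these sets. This proves Theorem \ref{main-ae}(ii).

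Next let $\tau$ be as in Theorem \ref{main-O1}(ii). For fixed $k$ and $\eps = k/\log m$, we have $m\,\tau(2\eps/m)\to0$ as $m\to\infty$. So we can choose $m_k$ such that $\eps_k \coloneqq k/\log m_k \leq 1$ and $m_k\tau(2\eps_k/m_k) \leq 2^{-k}$, with $m_k\to\infty$. Use \eqref{holes} with parameters $m_k,\eps_k$ for $\nu_k \leq n<\nu_{k+1}$, where the thresholds $\nu_k$ increase fast enough for it to apply. Then
\[ \lambda_n \leq \frac2\pi\log n-\frac{k}{2\pi^2}+O(1) \]
outside $H(m_k,\eps_k)$. Hence $S\subset\bigcup_{k \geq k_0}H(m_k,\eps_k)$ for every $k_0$, and so $S$ has zero Hausdorff $\tau$-measure. \qed

\subsection{Proof of Theorem \ref{main-O1}(iii)}

Here we arrange for the exceptional sets to be pairwise disjoint. Let $R>0$. Fix two non-zero even Lipschitz functions $\chi,\chi'\colon\T\to[0,1]$ with disjoint supports. We construct compact sets $K_j$ and open sets $U_j\supset K_j$, all symmetric under $\theta\mapsto-\theta$, starting from $K_0=U_0=\T$.

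Given $K_{j-1}\subset U_{j-1}$, choose an even Lipschitz function $\rho\colon\T\to[0,1]$ with support in $U_{j-1}$ that equals $1$ on a neighborhood of $K_{j-1}$. For a large integer $m$ set
\[ g_j(\theta) \coloneqq 2^{-j-1}\rho(\theta)\chi(m\theta), \qquad g_j'(\theta) \coloneqq 2^{-j-1}\rho(\theta)\chi'(m\theta), \]
where the prime is a label and not a derivative. Let $K_j$ and $K_j'$ be the supports of $g_j$ and $g_j'$. They are disjoint compact subsets of $U_{j-1}$. By \eqref{periods}, we can take $m$ so large that
\begin{equation}\label{big}
 \Lop g_j \geq R_j \text{ on } K_{j-1}\setminus K_j, \qquad \Lop g_j' \geq R_j \text{ on } K_{j-1}\setminus K_j',
\end{equation}
where $R_j \coloneqq R+\sum_{i<j}\sup|\Lop g_i|$. Finally put $U_j \coloneqq U_{j-1}\setminus K_j'$. Since $K_j'\subset U_{j-1}\setminus U_j$, the sets $K_j'$ are pairwise disjoint.

Consider the even Lipschitz function
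\[ g^{(k)} \coloneqq g_1+\dots+g_{k-1}+g_k', \]
which takes values in $[0,\frac12]$. We claim that $\Lop g^{(k)} \geq R$ outside $K_k'$. Let $\theta\notin K_k'$, and let $j \leq k$ be the largest index with $\theta\in K_{j-1}$. By \eqref{big}, the $j$th summand of $g^{(k)}$ contributes at least $R_j$ to $\Lop g^{(k)}(\theta)$. The later summands are non-negative and vanish at $\theta$, so their contributions are non-negative. The earlier summands contribute at least $R-R_j$ in total. This proves the claim.

Now use the nodes of \eqref{gain} with $g=g^{(k)}$ for $\nu_k \leq n<\nu_{k+1}$, where the $\nu_k$ increase fast enough for the Lipschitz condition to hold. Each $\theta$ lies in at most one of the sets $K_k'$. Therefore
\[ \limsup_{n\to\infty}\left(\lambda_n(x)-\frac2\pi\log n\right) \leq -\frac R\pi+O(1) \qquad \text{for every } x\in[-1,1]. \]
The implied constant is absolute, so it suffices to take $R$ large in terms of $M$. \qed

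\subsection{Equality in Corollary \ref{dist}(i)}\label{sharp-dist}

Fix $0<\eta<s/3$. Choose an even Lipschitz function $\chi\colon\T\to[\eta,1]$, with mean at most $s-\eta$, that equals $1$ when $\|\theta\| \leq (s-3\eta)\pi$. Apply Lemma \ref{mod} with $w(\theta) = \chi(m\theta)$ and $m \coloneqq \lfloor n/L^3\rfloor$. If $\|m\theta\| \leq (s-3\eta)\pi$, then \eqref{periods} gives, for large $n$,
\[ \lambda_n(\cos\theta) \leq \frac2\pi(s-\eta)L+O_\eta(\log L) \leq s\cdot\frac2\pi\log n. \]
The indicator function of these $\theta$ has period $2\pi/m$, and so converges weak-$*$ to its mean $s-3\eta$. Hence the measure of the corresponding set of $x\in E$ tends to $(s-3\eta)|E|$. Letting $\eta$ tend to zero sufficiently slowly with $n$ produces an array for which equality holds. \qed

\end{document}
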